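\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremLS}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\Aord}{\mathcal A^{\mathrm{ord}}}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
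\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fT}{\mathfrak T}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ad}{ad}

\title[Andr\'e--Pink--Zannier in characteristic $p$]{The Andr\'e--Pink--Zannier conjecture for ordinary points in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Andr\'e--Pink--Zannier conjecture, with no assumption on monodromy, for prime-to-$p$ isogeny classes of ordinary abelian varieties over function fields of characteristic $p>2$. The components of the closure of a subset of such a class are weakly special up to a base defined over $\overline{\mathbb F}_p$, and this base is absent for rigid points. The same method proves the Zilber--Pink conjecture for ordinary subvarieties of the Siegel variety that have big monodromy and are not defined over $\overline{\mathbb F}_p$.
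\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Isogeny classes}
The Andr\'e--Pink--Zannier conjecture is the counterpart of the Mordell--Lang conjecture for Shimura varieties. In characteristic zero, it predicts that the irreducible components of the Zariski closure of a subset of a Hecke orbit are weakly special. Pink proved it for Galois generic points \cite{pink}, Orr for curves in the Siegel variety \cite{orr}, and Richard and Yafaev for Shimura varieties of abelian type \cite{ry}.

In characteristic $p$, the Mordell--Lang statement is a theorem of Hrushovski \cite{hru}, and it has to allow for exceptions coming from finite fields. For the Siegel variety, Shankar and Tsimerman showed that some isogeny class over $\overline{\mathbb F_p(t)}$ avoids a given divisor \cite{st}. The conjecture itself was taken up by Lam and Shankar in \cite{ls}. They explain that one should work with ordinary points, and that the naive statement is expected to fail for points defined over a finite field. Their main result is the following.

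\begin{theoremLS}[{\cite[Theorem 1.2]{ls}}]
Let $x$ be an ordinary $\overline{\mathbb F_p(t)}$-point of a simple Shimura variety of Hodge type with hyperspecial level at $p$. Assume that its geometric $\ell$-adic monodromy is Zariski dense in the derived group. Then the closure of any infinite subset of the prime-to-$p$ Hecke orbit of $x$ is a union of connected components.
\end{theoremLS}

They expect that the hypothesis on monodromy can be removed. Without it, proper weakly special subvarieties appear, and these must be recognised from within characteristic $p$. It is not even known that the monodromy group of $x$ comes from a Shimura subvariety: this is the characteristic $p$ Mumford--Tate conjecture \cite{jiang1,jiang2}, which we neither use nor prove in general.

\subsection{The ordinary locus}
Fix an odd prime $p$, and put $k=\overline{\mathbb F}_p$. Let $\A$ be the moduli scheme over $\ZZ_{(p)}$ of principally polarized abelian varieties of dimension $g$, with a full level structure of level at least $3$ and prime to $p$. Let $\Aord$ be the ordinary locus of $\A_k$, and let $n=g(g+1)/2$. The letter $L$ denotes an algebraically closed extension of $k$, and $C_L$ an algebraic closure of the fraction field of the ring of Witt vectors $\WW(L)$.

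In characteristic zero, a weakly special subvariety is a component of the image, under one Shimura morphism, of a fibre of another. We call a closed subvariety of $\Aord_L$ \emph{special}, or \emph{weakly special}, if it is an irreducible component of the ordinary part of the reduction of such a subvariety of $\A_{C_L}$.

The completion of $\Aord_L$ at a point is a formal torus, by Serre--Tate theory. A subvariety is \emph{Tate-linear} if its completion at a smooth point is a formal subtorus. Special subvarieties are Tate-linear by a theorem of Noot \cite{noot}, and in characteristic zero Moonen proved a converse \cite{moonen}. Chai conjectured the converse over $k$ \cite[Conjecture 7.2]{chai}. Jiang proved it inside products of GSpin Shimura varieties \cite{jiang1}, and for proper subvarieties with unramified $p$-adic monodromy \cite{jiang2}.

A point $x\in\Aord(L)$ will be called \emph{rigid} if no nonzero bilinear form on the \'etale $p$-adic Tate module of $A_x$ is invariant under an open subgroup of the absolute Galois group of $k(x)$. This condition excludes isogeny factors defined over $k$.

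\subsection{Our main results}
The main result of the paper combines Theorem~\ref{thm apz} and Proposition~\ref{prop rigid}.

\begin{theoremA}
Let $x\in\Aord(L)$, let $\Sigma$ be a set of points whose abelian varieties are prime-to-$p$ isogenous to $A_x$, and let $V$ be an irreducible component of the Zariski closure of $\Sigma$ in $\Aord_L$.
\begin{enumerate}[(a)]
\item There exist a variety $W$ over $k$, a variety $V'$ over $L$, and dominant morphisms $V\leftarrow V'\to W_L$, the first quasi-finite, with two properties. Every component of a fibre of $V'\to W_L$ maps onto a dense subset of a weakly special subvariety. The points of $V'$ lying over both $\Sigma$ and $W(k)$ are Zariski dense.
\item If $x$ is rigid, then $V$ is weakly special. This applies whenever the centre of $\End(A_x)\otimes\QQ$ is a product of totally real fields, and in particular whenever $\End(A_x)=\ZZ$.
\end{enumerate}
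\end{theoremA}

Part (a) is the analogue of Hrushovski's description: whatever is not weakly special comes from the $k$-points of a constant variety. Part (b) has a version for Shimura varieties of Hodge type, in which big monodromy is a special case of rigidity (Corollary~\ref{cor hodge}). Isogenies of degree divisible by $p$ must be excluded, because the Frobenius twists of $x$ are dense in a variety defined over $k$ which is usually not special.

Our second result is Theorem~\ref{thm zp}. A component $Y$ of $V\cap\mathcal S$, with $\mathcal S$ special, is \emph{atypical} if $\dim Y>\dim V+\dim\mathcal S-n$.

\begin{theoremB}
Let $V\subset\Aord_L$ be a closed subvariety whose $\ell$-adic monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. If $V$ is not defined over $k$, then its atypical subvarieties are not Zariski dense in $V$. If $V$ is defined over $k$, the same holds for the atypical subvarieties of positive dimension.
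\end{theoremB}

For example, such a curve, if not defined over $k$, has only finitely many points on special subvarieties of codimension at least $2$. The distinction between the two cases is necessary, since every $k$-point is special. For related results in characteristic zero, see \cite{bku,bd}.

To identify the fibres in Theorem A we need the following statement, which is Theorem~\ref{thm linear L}. For $L=k$, Theorem~\ref{thm linear k} gives the conclusion ``special'' of Chai's conjecture.

\begin{theoremC}
Every closed Tate-linear subvariety of $\Aord_L$ is weakly special.
\end{theoremC}

After spreading out over $k$, an isogenous or atypical point becomes a subvariety on which the Serre--Tate coordinates satisfy extra multiplicative relations. These relations have a $p$-adic limit, and we turn the limit into an algebraic fibration. Taking $p$-adic limits is an idea of Abramovich and Voloch in the Mordell--Lang problem \cite{av}. The fibration comes from a stabilizer argument modelled on that of Ax \cite{ax}. Versions of Ax's theorem in characteristic $p$ are due to Kowalski \cite{kow1,kow2}. In \cite{kow2} he also takes $p$-adic limits of lattices of relations, for algebraic tori, and announces a general formal intersection theorem; we do not use these results. Theorem C is proved by an auxiliary polynomial argument. The passage from $k$ to $L$ quotes one theorem from the preprint \cite{jiang2}.

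\subsection{Outline}
Section~\ref{sec prelim} fixes conventions and proves two algebraic lemmas. Section~\ref{sec siegel} sets up Serre--Tate coordinates in families and states the results we quote. The fibration is built in Section~\ref{sec fibration}. Section~\ref{sec linear} proves Theorem C, and Section~\ref{sec applications} proves Theorems A and B.

\section{Preliminaries and conventions}\label{sec prelim}

\subsection{Varieties and fibrations}
Varieties are integral and separated. An invariant of a singular variety means the corresponding invariant of its smooth locus. A \emph{cover} is a quasi-finite dominant morphism of varieties, possibly inseparable. A \emph{fibration} is a smooth surjective morphism of smooth varieties with geometrically connected fibres. Any dominant rational map becomes a fibration after passing to covers of its source and target.

A sequence of subvarieties is \emph{generic} if each proper closed subset contains only finitely many of its terms. Over a countable field, a family of subvarieties with dense union contains a generic sequence.

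\subsection{Graded Lie algebras}
Let $\VV=\VV^0\oplus\VV^1$ be a finite-dimensional graded $\Qp$-vector space, so that $\mathfrak{gl}(\VV)$ is graded in degrees $-1,0,1$. Let $\fg\subset\mathfrak{gl}(\VV)$ be a graded semisimple subalgebra. The grading of a simple ideal $\fa$ is induced by an element $\mu_\fa\in\fa^0$. We call $\fa$ \emph{noncompact} if $\fa^1\ne0$.

\begin{lemma}\label{lem lie}
\begin{enumerate}[(a)]
\item The $\fg^0$-stable subspaces of $\fg^1$ are the sums of spaces $\fa^1$.
\item In a finite-dimensional $\fg$-module, a vector killed by $\fg^{\ge0}$ is killed by $\fg$.
\item If $\fg'$ is another graded semisimple subalgebra and $\fg'^{\,\ge0}\subset\fg$, then $\fg'\subset\fg$.
\end{enumerate}
\end{lemma}
\begin{proof}
The subalgebra $\fg^{\ge0}$ is parabolic, which gives (b). Each nonzero $\fa^1$ is the abelian nilradical of a parabolic in a simple algebra, hence is irreducible under $\fa^0$. The elements $\mu_\fa$ distinguish these modules, which gives (a).

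For (c), consider the orthogonal projection of $\mathfrak{gl}(\VV)$ onto $\fg$ for the trace form. It commutes with $\ad\fg'^{\,\ge0}$, hence with $\ad\fg'$ by (b). So $\fg\cap\fg'$ is an ideal of $\fg'$ containing a parabolic subalgebra, and equals $\fg'$.
\end{proof}

\subsection{Witt components}
Let $R$ be a ring without $p$-torsion, with a lift $\varphi$ of Frobenius. The equations
\[
\sum_{i=0}^{\nu}p^i s_i(a)^{p^{\nu-i}}=\varphi^\nu(a)\qquad(\nu\ge0)
\]
define elements $s_i(a)\in R$ and a ring homomorphism $s:R\to\WW(R/p)$, functorial in $(R,\varphi)$. Since $p=VF$ on $\WW(R/p)$, we have
\begin{equation}\label{eq witt}
s_\nu(p^\nu a)\equiv a^{p^\nu}\pmod p.
\end{equation}
The next estimate is of the kind that underlies the overconvergent Witt vectors of \cite{dlz}.

\begin{lemma}\label{lem witt}
Let $R=\Zp\langle x_1,\dots,x_e\rangle$ and $\varphi(x_j)=x_j^p+pa_j$, with each $a_j\in R$ overconvergent. There is a constant $C$ such that, for every polynomial $P\in R$ of degree at most $D$, the polynomial $s_\nu(P)\bmod p$ has degree at most $p^\nu(D+C\nu)$.
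\end{lemma}
\begin{proof}
Put $v_\delta(\sum c_\alpha x^\alpha)=\inf_\alpha(v_p(c_\alpha)-\delta|\alpha|)$, and choose $\epsilon>0$ with $v_\epsilon(a_j)\ge-1$ for all $j$. For $0<\delta\le\epsilon$ we have $v_{\delta/p}(\varphi x_j)\ge-\delta$. Hence, for $f\in R$,
\[
v_{\delta/p}(\varphi f)\ge v_\delta(f),\qquad v_{\delta/p}(f)\ge v_\delta(f)/p,
\]
the second inequality because the coefficients of $f$ are integral.

We claim that $v_{\epsilon/p^\nu}(s_\nu(P))\ge-\epsilon D-\nu$. By the first inequality, $v_{\epsilon/p^\nu}(\varphi^\nu P)\ge-\epsilon D$. By the second inequality and induction, the same bound holds for $p^is_i(P)^{p^{\nu-i}}$ when $i<\nu$. So it holds for $p^\nu s_\nu(P)$, which is the claim. A monomial of $s_\nu(P)$ with unit coefficient therefore has degree at most $p^\nu(D+\nu/\epsilon)$.
\end{proof}

\section{The Siegel setting}\label{sec siegel}

Here we attach linear invariants to a family of ordinary abelian varieties, using the global canonical coordinates of Chai \cite[\S2]{chai}.

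\subsection{Serre--Tate coordinates in families}
Let $X$ be a smooth variety over an algebraically closed field of characteristic $p$, carrying an ordinary principally polarized abelian scheme $A$. Let $T$ be the Tate module of the \'etale quotient of $A[p^\infty]$, and put
\[
\Lambda=\mathrm{Sym}^2T,\qquad \fu=\Hom(\Lambda,\Qp).
\]
We fix a tower of connected finite \'etale covers $X_m\to X$ trivializing $T/p^m$, and use it to regard these sheaves as modules. For a subvariety of $X$ we choose a component of its preimage in the tower. For a subspace $\ft\subset\fu$, we write $\ft^\perp\subset\Lambda$ for its annihilator.

The connected-\'etale sequence of $A[p^m]$ gives homomorphisms
\[
q_m:\Lambda/p^m\longrightarrow H^1_{\mathrm{fppf}}(X_m,\mu_{p^m}),
\]
compatible with pullback and with deck transformations. Locally, $q_m(\lambda)$ is represented by a unit, well defined up to $p^m$-th powers. At a closed point $y$ of the tower, these classes assemble into an element $q(\lambda)_y\in1+\fm_y$ of the completed local ring. It is the pullback of the Serre--Tate coordinate $\lambda$.

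A function is a $p^m$-th power exactly when its Hasse derivatives of positive order less than $p^m$ vanish, and this can be tested at any one point. So the condition $q(\lambda)_y=1$ does not depend on $y$. When it holds, we say that $\lambda$ is \emph{trivial on $X$}.

\begin{definition}
We denote by $\fu_X\subset\fu$ the annihilator of the elements of $\Lambda$ that are trivial on $X$. If $X\to W$ is a fibration, $\fu_{X/W}$ denotes the corresponding space for its geometric generic fibre.
\end{definition}

Both are lisse subsheaves of $\fu$, and they do not change under extension of the base field. The stalk of $\fu_X$ is the rational cocharacter space of the smallest formal subtorus containing the image of the formal germ of $X$. Thus $\dim\fu_X$ is at least the dimension of the image of $X$ in the moduli space, with equality exactly when that image is Tate-linear.

For a morphism $Y\to X$ we have $\fu_Y\subset\fu_X$. Equality holds if the morphism is dominant, as one sees at a point where it is flat. For a product $A_1\times A_2$, the space $\fu_X$ lies in $\fu_1\oplus\fu_2$, with the obvious notation, and projects onto the space attached to each factor.

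\begin{lemma}\label{lem fibres}
Let $X\to W$ be a fibration over $k$.
\begin{enumerate}[(a)]
\item If a variety $Y$ maps into a geometric fibre, then $\fu_Y\subset\fu_{X/W}$.
\item The sheaf $\fu_X/\fu_{X/W}$ is constant on each closed fibre.
\item If $Y\subset X$ dominates $W$, then $\fu_X=\fu_Y+\fu_{X/W}$.
\item At a point of the diagonal, every $(a,a')\in\fu_{X\times_WX}$ satisfies $a-a'\in\fu_{X/W}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda\in\fu_{X/W}^\perp$. Choose local \'etale coordinates $(w,z)$, with $w$ pulled back from $W$, and let the unit $a$ represent $q_m(\lambda)$. Since $a$ is a $p^m$-th power on the geometric generic fibre, we have $\partial_z^{(\beta)}a=0$ for $0<|\beta|<p^m$. This identity restricts to every fibre, which proves (a).

It also shows that $q(\lambda)_y$ lies in the completed local ring of $W$ at the image of $y$. This proves (d). It proves (c) as well, if we take for $y$ a point at which $Y\to W$ is flat.

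The Taylor coefficients of $q(\lambda)_y$ are the values at $y$ of the functions $\partial_w^{(\alpha)}a/a$, which do not depend on $m$ once $p^m>|\alpha|$. These functions are therefore killed by all $\partial_z^{(\beta)}$ with $\beta\ne0$, and are locally constant along the fibres. So $q(\lambda)_y$ does not change when $y$ moves in a connected component of a fibre of the tower over $W$. Hence the fundamental group of a fibre acts trivially on $\fu_{X/W}^\perp/\fu_X^\perp$, which proves (b).
\end{proof}

\subsection{Monodromy}
Suppose that $X$ is defined over $k$. Put $\VV=(T\oplus T^\vee)\otimes\Qp$, with $T$ in degree $0$ and $T^\vee$ in degree $1$. Then $\mathfrak{sp}(\VV)^1=\fu$. Let $\fl_X\subset\mathfrak{sp}(\VV)^0$ be the Lie algebra of the Zariski closure of the image of $\pi_1(X)$. It is unchanged under covers, and $\fl_Y\subset\fl_X$ for $Y\to X$.

\begin{theorem}\label{thm monodromy}
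There is a graded semisimple subalgebra $\fg_X\subset\mathfrak{sp}(\VV)$ with $\fg_X^0=\fl_X$ and $\fg_X^1=\fu_X$. For $\ell\ne p$, the pair $(\fg_X,\VV)$ becomes isomorphic, over an algebraically closed field containing $\Qp$ and $\QQ_\ell$, to the Lie algebra of the $\ell$-adic monodromy group of $X$ acting on the rational Tate module.
\end{theorem}

This theorem collects known results. The algebra $\fg_X$ is that of the geometric monodromy group of the overconvergent $F$-isocrystal of $A$. Its semisimplicity and the comparison with $\ell$ are in \cite{pal,da20}. By D'Addezio's parabolicity theorem \cite{da23}, $\fg_X^{\ge0}$ is the algebra of the convergent monodromy group. The Levi quotient is identified in \cite{crew}, and the unipotent radical in \cite[\S\S3--4]{chai} and \cite[Theorem II]{dvh}. By Lemma~\ref{lem lie}(c), $\fg_X$ is determined by $\fl_X$ and $\fu_X$.

\subsection{Canonical lifts}\label{subsec lifts}
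Fix embeddings of $\overline\QQ$ in $\mathbb C$ and in $C_k$, and let $y\in\Aord(k)$. The completion of $\A_{\WW(k)}$ at $y$ is a formal torus with character group $\Lambda$, whose origin is the canonical lift $\tilde A_y$ \cite{katz}. We write $\fT_\ft$ for the subtorus attached to a subspace $\ft\subset\fu$. The rational $p$-adic Tate module of $\tilde A_y$ is canonically split, so a generator of $\Zp(1)$ identifies
\[
\VV=H_1(\tilde A_y(\mathbb C),\QQ)\otimes\Qp .
\]
We shall use four standard facts.

\begin{enumerate}[(L1)]
\item Division by the canonical subgroup defines a lift $\varphi$ of Frobenius on the $p$-adic completion of $\A$ along the ordinary locus. It raises the Serre--Tate coordinates to the $p$-th power \cite{katz}, so it preserves each $\fT_\ft$. It is overconvergent \cite[\S III.2]{scholze}: the point $y$ has an affine neighbourhood $U\subset\A$, with ordinary special fibre, such that $\varphi$ maps $\OO(U)$ into its weak completion.

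\item For $u\in\fu$, let $y_u\in\A(\overline\QQ)$ correspond to the abelian variety $p$-quasi-isogenous to $\tilde A_y$ whose Tate module is $(1+u)T_p\tilde A_y$, with the induced polarization and level structure. As $u$ runs through the elements of $\ft$ for which $p^ru$ is integral, $y_u$ runs through the points of $\fT_\ft[p^r]$. See \cite{djn}, and \cite{howe} for this action of unipotent quasi-isogenies.

\item Let $y$ be defined over a finite field $k_0$. Its Frobenius endomorphism $\pi$ lifts to $\tilde A_y$. Let $\mathbf S$ be the Zariski closure of $\pi^{\ZZ}$ in $\mathrm{GL}(H_1(\tilde A_y(\mathbb C),\QQ))$. The Hodge cocharacter and the grading of $\VV$ both give weight $v_p(\alpha)/v_p(|k_0|)$ to the $\alpha$-eigenspace of $\pi$. They are therefore the same cocharacter of $\mathbf S$, and the Mumford--Tate group of $\tilde A_y$ lies in $\mathbf S$.

\item The completion at $y$ of a special subvariety $\mathcal S\subset\Aord$ is, as a set, a finite union of formal subtori \cite{noot}, \cite[\S4]{moonen}. So $\dim\fu_Y\le\dim\mathcal S$ for every $Y$ mapping into $\mathcal S$.
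\end{enumerate}

We also need the monodromy of special subvarieties. The following is the implication $\mathrm{logAL}_p\Rightarrow\mathrm{MT}_p$ of \cite[\S1.1]{jiang2}, in a case where its hypothesis holds by (L4).

\begin{theorem}[Jiang]\label{thm jiang}
Let $Z$ be a smooth open subset of a special subvariety of $\Aord$, and let $y\in Z(k)$. Then $\fg_Z=\Lie(\mathbf H)\otimes\Qp$, where $\mathbf H$ is the derived group of the Mumford--Tate group of $Z$. The latter is a reductive $\QQ$-subgroup of $\mathrm{GSp}(H_1(\tilde A_y(\mathbb C),\QQ))$ containing the Mumford--Tate group of $\tilde A_y$.
\end{theorem}

\section{Constructing the fibration}\label{sec fibration}

In this section $X$ is a smooth $k$-variety of dimension $d$ carrying an ordinary principally polarized abelian scheme, and $\ft\subset\fu$ is any subspace. We do not assume that $\ft$ is stable under monodromy. We first measure the rank of the coordinates in $\ft^\perp$, and then extract an algebraic fibration from them.

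\subsection{The rank of a system of coordinates}
Let $K$ be a separable closure of $k(X)$ containing the function fields of the $X_m$. Let $(\OO,\fm)$ be the completed local ring of $X_K$ at the tautological point, a power series ring in $d$ variables over $K$. Let $\tau:K\to\OO$ be the Taylor expansion. Then
\[
\OO/\fm^{[p^m]}=K\otimes_{K^{p^m}}K,\qquad\tau(a)=1\otimes a .
\]
If $a_m\in K^\times$ represents $q_m(\lambda)$, the Serre--Tate coordinate $\lambda$ at this point is
\[
\theta_\lambda=\lim_m\tau(a_m)/a_m .
\]

\begin{definition}
We put $\rho(\ft)=d-\dim\OO/(\theta_\lambda-1:\lambda\in\ft^\perp)$.
\end{definition}

We have $\rho(\fu_X)=0$, and Krull's theorem gives
\begin{equation}\label{eq krull}
\rho(\ft)\le\rho(\ft')+\dim\ft'/\ft\qquad\text{for }\ft\subset\ft' .
\end{equation}
Write $\rho=\rho(\ft)$. Let $K_m\subset K$ be the field generated over $K^{p^m}$ by representatives of the $q_m(\lambda)$, $\lambda\in\ft^\perp$, and let $[K_m:K^{p^m}]=p^{e_m}$.

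\begin{lemma}\label{lem graph}
We have $e_m=\rho m+O(1)$. There are $\lambda_1,\dots,\lambda_\rho\in\ft^\perp$ such that the map
\[
R=K[[u_1-1,\dots,u_\rho-1]]\longrightarrow\OO,\qquad u_j\longmapsto\theta_{\lambda_j},
\]
is faithfully flat, and its image contains $\theta_\lambda$ for all $\lambda\in\ft^\perp$.
\end{lemma}
\begin{proof}
The quotient of $\OO/\fm^{[p^m]}$ by the elements $\theta_\lambda-1$ is $K\otimes_{K_m}K$, which has length $p^{md-e_m}$. This length lies between two constant multiples of $p^{m(d-\rho)}$, which proves the first assertion.

The minimal number of generators of the purely inseparable extension $K_m/K^{p^m}$ is $\log_p[K_m:K^{p^m}K_m^p]$, and every generating set contains a generating subset of this size. Since $K^{p^m}K_m^p=K_{m-1}^p$, this number is $e_m-e_{m-1}$. It does not decrease with $m$, because $K_{m-1}=K^{p^{m-1}}K_m$. So it equals $\rho$ for large $m$. Some $\rho$ members $\lambda_1,\dots,\lambda_\rho$ of a basis of $\ft^\perp$ thus generate $K_m$ for infinitely many $m$, and hence for all $m$.

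It follows that each $\theta_\lambda\bmod\fm^{[p^m]}$ is in the image of $R/((u_j-1)^{p^m})_j$. Its preimages form an inverse system of nonempty finite-dimensional affine spaces, so $\theta_\lambda$ is in the image of $R$. The $\rho$ elements $\theta_{\lambda_j}-1$ then generate an ideal of height $\rho$. They form a regular sequence, and the local map $R\to\OO$ is flat.
\end{proof}

\begin{lemma}\label{lem limit}
Let $(Y_i)$ be a generic sequence of subvarieties of $X$ of codimension at most $c$. Suppose that $\fu_{Y_i}\subset\ft_i$, where the subspaces $\ft_i$ converge to $\ft$ in a Grassmannian of $\fu$. Then $\rho(\ft)\le c$.
\end{lemma}
\begin{proof}
Fix $m$. Choose an open subset $U\subset X_m$ on which the classes $q_m(\lambda)$, for $\lambda$ in a basis of $\ft^\perp$, are represented by units $a_j$. The algebras
\[
\OO_{U,y}\big/\big(\fm_y^{[p^m]},\,a_j-a_j(y)\big),\qquad y\in U(k),
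\]
are the fibres of a coherent sheaf on $U$ of generic rank $[K:K_m]=p^{md-e_m}$. After shrinking $U$, they all have this dimension.

For large $i$ we have $\ft_i^\perp\equiv\ft^\perp\pmod{p^m}$, and the chosen component $Y$ over $Y_i$ meets $U$. At a smooth point $y\in Y\cap U$, the $a_j$ restrict to $p^m$-th powers on $Y$. So the algebra above surjects onto $\OO_{Y,y}/\fm_y^{[p^m]}$, whose dimension is at least $p^{m(d-c)}$. Thus $e_m\le mc$ for all $m$, and Lemma~\ref{lem graph} concludes.
\end{proof}

\subsection{Defining the fibration}
We identify $R$ with its image and write $\theta=(\theta_{\lambda_1},\dots,\theta_{\lambda_\rho})$. For $\lambda\in\ft^\perp$ there is a unique series $\Phi_\lambda$, with coefficients in $K$, such that $\theta_\lambda=\Phi_\lambda(\theta)$. The fibration is defined by the coefficients of these series.

\begin{theorem}\label{thm fibration}
There are a cover $X'\to X$ and a fibration $X'\to W$ such that
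\[
\dim W+\dim\,(\fu_{X'/W}+\ft)/\ft\ \le\ \rho(\ft).
\]
\end{theorem}
\begin{proof}
Let $\OO'$ be the completion of $K\otimes_kK\otimes_kK$ along the diagonal. The three pairs of factors give maps $p_{01},p_{02},p_{12}:\OO\to\OO'$, and $p_{02}(\theta_\lambda)=p_{01}(\theta_\lambda)\,p_{12}(\theta_\lambda)$. Regard $\OO$ as a subring through $p_{01}$, and put $\theta'=p_{12}(\theta)$. Then
\[
\Phi_\lambda(\theta\theta')=\Phi_\lambda(\theta)\,\Phi_\lambda^\tau(\theta'),
\]
where $\Phi_\lambda^\tau$ is obtained by applying $\tau$ to the coefficients. The map $\OO[[u-1]]\to\OO'$ sending $u$ to $\theta'$ is flat, by the argument of Lemma~\ref{lem graph}, and hence injective. Therefore
\begin{equation}\label{eq cocycle}
\Phi_\lambda^\tau(u)=\Phi_\lambda(\theta u)/\Phi_\lambda(\theta)\qquad\text{in }\OO[[u-1]].
\end{equation}
In particular $\tau(c)\in R$ for each coefficient $c$ of each $\Phi_\lambda$. Let $I\subset R$ be the ideal generated by the elements $\tau(c)-c$.

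By \eqref{eq cocycle}, $R/I$ represents the functor
\[
H=\{v\in\widehat{\mathbb G}_m^{\,\rho}:\ \Phi_\lambda(vu)=\Phi_\lambda(v)\Phi_\lambda(u)\text{ for all }\lambda\in\ft^\perp\}.
\]
This is a subgroup, and $v\mapsto(\Phi_\lambda(v))_\lambda$ embeds it as a closed formal subgroup of $\Hom(\ft^\perp,\widehat{\mathbb G}_m)$. Closed subgroups of diagonalizable groups are diagonalizable. So $H=\Hom(\ft^\perp/M,\widehat{\mathbb G}_m)$ for a submodule $M$, and
\[
\operatorname{rank}(\ft^\perp/M)=\dim R/I,\qquad\theta_\lambda\equiv1\pmod I\quad(\lambda\in M).
\]

Choose, among the coefficients $c$, a transcendence basis $c_1,\dots,c_b$ of the field they generate over $k$. The quotient $\OO/(\tau(c_j)-c_j)_j$ is a completed local ring of the generic fibre of $(c_1,\dots,c_b)$, so it has dimension $d-b$. By flatness,
\[
\dim R/I+(d-\rho)=\dim\OO/I\OO\le d-b .
\]
Hence $\operatorname{rank}(\ft^\perp/M)\le\rho-b$.

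Pass to covers so that $(c_1,\dots,c_b)$ gives rise to a fibration $X'\to W$ with $\dim W=b$. The ring $\OO$ maps to the completed local ring, at the tautological point, of a geometric generic fibre over $\overline K$. Every coefficient $c$ is algebraic over $k(c_1,\dots,c_b)$, so $\tau(c)$ becomes the constant $c$ there. Thus $I$ maps to zero, and the elements of $M$ are trivial on that fibre. This means that $M\subset(\fu_{X'/W}+\ft)^\perp$, which gives the inequality.
\end{proof}

\section{Tate-linear subvarieties}\label{sec linear}

We now prove Theorem C. Over $k$, we show that the formal torus lifting a Tate-linear subvariety is algebraic, by comparing a zero estimate with the small heights of its torsion points. The case of an arbitrary field is then deduced in families.

\subsection{Two estimates}
Let $Z\subset\Aord$ be Tate-linear of dimension $d$, and let $y\in Z(k)$ be a smooth point. Let $k_0$ be a finite field over which $Z$ and $y$ are defined. The special fibre of $\fT=\fT_{\fu_Z}$ is the completion of $Z$ at $y$. Choose $U$ as in (L1), and generators $x_1,\dots,x_e$ of the $\ZZ_{(p)}$-algebra $\OO(U)$.

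If $P\in\ZZ[x_1,\dots,x_e]$ does not vanish on $\fT$, write
\[
P|_\fT=p^{\nu(P)}f_P,\qquad 0\ne\bar f_P:=f_P\bmod p\ \in\widehat\OO_{Z,y}.
\]
The constants $C_1,C_2,\dots$ depend only on the choices made so far.

\begin{lemma}\label{lem zero}
The series $\bar f_P$ is defined over $k_0$. If $\deg P\le D$, its order of vanishing is at most $C_1(D+\nu(P))$.
\end{lemma}
\begin{proof}
By (L1), $\varphi$ lifts to an endomorphism of $\Zp\langle x_1,\dots,x_e\rangle$ as in Lemma~\ref{lem witt}, and restriction to $\fT$ commutes with the Frobenius lifts. Put $\nu=\nu(P)$. By \eqref{eq witt}, $\bar f_P^{\,p^\nu}$ is the restriction to $Z$ of the polynomial $s_\nu(P)\bmod p$. This polynomial has coefficients in $\mathbb F_p$ and degree at most $p^\nu(D+C\nu)$. By B\'ezout's theorem, its order at $y$ on $Z$ is at most its degree times the degree of $Z\cap U\subset\mathbb A^e$. Dividing by $p^\nu$ gives the bound.
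\end{proof}

\begin{lemma}\label{lem galois}
There is a number field $F$ such that each set $\fT[p^r]\subset U(\overline\QQ)$ is stable under $\Gal(\overline\QQ/F)$. The coordinates of the points of $\fT[p^r]$ have absolute logarithmic height at most $C_2(r+1)$.
\end{lemma}
\begin{proof}
Take $F$ so large that $\tilde A_y$ is defined over it, with its polarization and level structure, and that $\Gal(\overline\QQ/F)$ acts on $\VV$ through the Mumford--Tate group. This is possible by the theory of complex multiplication. By (L3), the action is through $\mathbf S(\Qp)$.

Since $Z$ is defined over $k_0$, the space $\fu_Z$ is stable under the Frobenius of $y$. Up to a scalar, this is the action of $\pi$ by conjugation, so $\fu_Z$ is stable under $\mathbf S$. A Galois element acting by $\gamma\in\mathbf S(\Qp)$ preserves $T_p\tilde A_y$, and so carries $y_u$ to $y_{\gamma u\gamma^{-1}}$. The first assertion follows from (L2).

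The abelian variety of a point of $\fT[p^r]$ is related to $\tilde A_y$ by an isogeny of degree at most $p^{2gr}$. Its stable Faltings height is thus $O(r+1)$. The comparison between Faltings heights and Weil heights \cite{faltings} gives the second assertion.
\end{proof}

\subsection{The case of $\overline{\mathbb F}_p$}

\begin{theorem}\label{thm linear k}
Every closed Tate-linear subvariety $Z\subset\Aord$ is special.
\end{theorem}
\begin{proof}
It suffices to show that the functions $x_j|_\fT$ generate a field of transcendence degree at most $d$ over $\QQ$. Indeed, the Zariski closure of $\fT$ in $\A$ then has relative dimension at most $d$, and its special fibre contains $Z$. The torsion points of $\fT$ are CM points, and they are dense in the generic fibre. By the Andr\'e--Oort conjecture for $\A$ \cite{tsimerman}, the geometric components of the generic fibre are special, and $Z$ is a component of the reduction of one of them.

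Suppose, then, that $x_1,\dots,x_{d+1}$ are algebraically independent on $\fT$. Let $D$ be large, and let $\mathcal P$ be the group of integer polynomials of degree at most $D$ in these variables. Filter it by the subgroups $\mathcal P_j=\{P:\nu(P)\ge j\}$. By Lemma~\ref{lem zero}, the map $P\mapsto p^{-j}P|_\fT\bmod p$ embeds $\mathcal P_j/\mathcal P_{j+1}$ in the space of jets of order $C_1(D+j)$ on $Z$ over $k_0$. Hence
\[
\log\,[\mathcal P:\mathcal P_j]\le C_3\,j^{d+1}\qquad(j\ge D).
\]
On the other hand, at least $\exp(D^{d+2}/(d+1)!)$ elements of $\mathcal P$ have all coefficients in $[0,\exp D]$. By the pigeonhole principle there is a nonzero $P\in\mathcal P$, with coefficients at most $\exp D$ in absolute value, such that
\begin{equation}\label{eq siegel}
\nu:=\nu(P)\ge D^{(d+2)/(d+1)}/C_4 .
\end{equation}

Let $z\in\fT[p^r]$, and suppose that $P(z)\ne0$. By Lemma~\ref{lem galois}, the height of $P(z)$ is at most $C_5D(r+1)$, and all the conjugates of $z$ over $F$ lie on $\fT$. So a fraction at least $1/[F:\QQ]$ of the conjugates of $P(z)$ have $p$-adic absolute value at most $p^{-\nu}$. The product formula gives
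\[
\nu\log p\le C_5\,[F:\QQ]\,D\,(r+1).
\]
Consequently $f_P$ vanishes at all points of $\fT[p^r]$ for some integer $r\ge\nu/(C_6D)-2$.

The group scheme $\fT[p^r]$ is finite and flat with reduced generic fibre, so $f_P$ lies in its ideal. Therefore $\bar f_P$ vanishes to order at least $p^r$, and Lemma~\ref{lem zero} gives $p^r\le C_1(D+\nu)\le2C_1\nu$. But \eqref{eq siegel} gives $r\ge\nu^{1/(d+2)}/C_7-2$. These inequalities are incompatible when $D$, and hence $\nu$, is large.
\end{proof}

\subsection{Arbitrary base fields}

\begin{theorem}\label{thm linear L}
Every closed Tate-linear subvariety $V\subset\Aord_L$ is weakly special.
\end{theorem}
\begin{proof}
Let $d=\dim V$. Choose a fibration $X\to B$ over $k$, with $X\subset\Aord\times B$ locally closed and $k(B)\subset L$, such that $X\times_B\Spec L$ is open in $V$. Let $y\in X(k)$, and let $Z$ be the fibre through $y$. By Lemma~\ref{lem fibres}(a), $\fu_Z\subset\fu_{X/B}$. The second space has dimension $d=\dim Z$, so they are equal and $Z$ is Tate-linear. By Theorems~\ref{thm linear k} and~\ref{thm jiang}, $\fg_Z=\Lie(\mathbf H)\otimes\Qp$ for a semisimple $\QQ$-group $\mathbf H$ normalized by the Mumford--Tate group of $\tilde A_y$.

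By Lemma~\ref{lem lie}(a), $\fu_X=\fu_Z\oplus\fu'$ with $\fu'$ stable under $\fl_X$. Lemma~\ref{lem fibres}(b) shows that $\fl_Z$ kills $\fu'$. So does $\fu_Z$, since $\fu$ is abelian. By Lemma~\ref{lem lie}(b), $\fu'$ commutes with $\fg_Z$. Thus $\fu_X\subset\Lie(\mathbf N)\otimes\Qp$, where $\mathbf N$ is the identity component of the normalizer of $\mathbf H$ in $\mathrm{GSp}$. Consider the reductive group
\[
\mathbf Q=\{(a,a')\in\mathbf N\times\mathbf N:\ a^{-1}a'\in\mathbf H\},
\]
and let $\ft$ be the degree $1$ part of $\Lie(\mathbf Q)\otimes\Qp$. By Lemma~\ref{lem fibres}(d), we have $\fu_{X\times_BX}\subset\ft$ at $(y,y)$.

The Hodge structure of $\tilde A_y\times\tilde A_y$ factors through $\mathbf Q$. Let $\mathcal Q\subset\A_{\overline\QQ}\times\A_{\overline\QQ}$ be the image of the corresponding Shimura variety, a finite union of special subvarieties. The first projection $\mathbf Q\to\mathbf N$ has kernel $\mathbf H$. So each fibre of the first projection of $\mathcal Q$ is a finite union of weakly special subvarieties, of dimension $\dim\fg_Z^1=d$ by (L3). For $u\in\ft$ we have $1+u\in\mathbf Q(\Qp)$. By (L2), all torsion points of $\fT_\ft$ therefore lie on $\mathcal Q$, and so does the generic fibre of the Zariski closure of $\fT_\ft$ over $\WW(k)$.

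Shrink $X$ around $y$ so that it maps into a neighbourhood $U$ as in (L1). The Frobenius lift gives a homomorphism
\[
s:\OO(U\times U)\otimes\WW(k)\longrightarrow\WW\big(\OO(X\times_BX)\big).
\]
It kills every function vanishing on $\fT_\ft$. Indeed, this can be checked in the completed local ring at $(y,y)$, where $s$ factors through $\OO(\fT_\ft)$ by functoriality.

For an $L$-point $v$ of $X\times_B\Spec L$, let $\tilde v\in\A(\WW(L))$ be the lift given by $s$. We have shown that $(\tilde v,\tilde v')\in\mathcal Q$ for any two such points. Fix $v$. The reduction of the fibre of $\mathcal Q$ over $\tilde v$ then contains an open subset of $V$. So $V$ lies in the reduction of a weakly special subvariety of dimension $d$, and is a component of it.
\end{proof}

\section{Application to unlikely intersections}\label{sec applications}

\subsection{Isogeny classes}

\begin{theorem}\label{thm apz}
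Let $x$, $\Sigma$ and $V$ be as in Theorem A. Then there exist $V'$ and $W$ with the properties stated in part (a). If $x$ is rigid, then $W$ is a point and $V$ is weakly special.
\end{theorem}
\begin{proof}
The points of $\Sigma$ are defined over $\overline{k(x)}$, so we may assume that $L$ is this field. We may also assume that $c=\dim V>0$. Choose a generic sequence $(y_i)$ in $\Sigma\cap V$.

By spreading out, we find a dominant morphism $X\to B$ of smooth $k$-varieties, with $\overline{k(B)}=L$, and morphisms $f:X\to\Aord$ and $h:B\to\Aord$ with two properties. The map $h$ restricts to $x$, and a reduced irreducible component $V'$ of $X\times_B\Spec L$ is a cover of $V$ through $f$. Discarding finitely many $y_i$, we lift the others to $V'$. Their closures $Y_i\subset X$ form a generic sequence of subvarieties of codimension $c$, generically finite over $B$.

We are free to replace $X$ by a cover. Let $A_1$ and $A_2$ be the abelian schemes on $X$ defined by $f$ and $h$; all invariants refer to $A_1\times A_2$. We may assume that the Zariski closure of the image of $\pi_1(X)$ is connected. Every $\fl_X$-stable subspace of $\fu$ is then a lisse subsheaf on $X$, so the inclusions below do not depend on the lifts of the $Y_i$ to later covers.

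\smallskip\noindent\emph{Step 1: a limit of isogenies.}
Let $\fg_x$ be the algebra attached to $A_2$ on $B$ by Theorem~\ref{thm monodromy}. On a cover of $Y_i$ there is a prime-to-$p$ isogeny $A_2\to A_1$. It gives an isomorphism of $p$-divisible groups, hence a graded isomorphism $\alpha_i:\VV_2\to\VV_1$ matching the lattices, the monodromy and the extension classes. Put $\sigma_i(z)=(\alpha_iz\alpha_i^{-1},z)$ for $z\in\fg_x$. Then
\[
\fl_{Y_i}=\sigma_i(\fg_x^0),\qquad\fu_{Y_i}=\sigma_i(\fg_x^1),
\]
and $\sigma_i(\fg_x)\subset\fg_X$ by Lemma~\ref{lem lie}(c). The $\alpha_i$ lie in a compact set. After passing to a subsequence, the $\sigma_i$ converge to a homomorphism $\sigma:\fg_x\to\fg_X$ whose second component is the identity. Let $\ft=\sigma(\fg_x^1)$. Then $\ft\cap\fu_1=0$, and $\rho(\ft)\le c$ by Lemma~\ref{lem limit}.

\smallskip\noindent\emph{Step 2: the fibration.}
Apply Theorem~\ref{thm fibration} to $\ft$, and replace $X$ by the resulting cover. We get a fibration $X\to W$. Put $b=\dim W$ and $\fu_F=\fu_{X/W}$.

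Let $V_w$ be a component of a fibre of $V'\to W_L$. The scheme $A_2$ is constant on it, so $\fu_{V_w}\subset\fu_F\cap\fu_1$ by Lemma~\ref{lem fibres}(a). As $f$ is quasi-finite on $V_w$, we obtain
\[
c-b\le\dim V_w\le\dim\fu_{V_w}\le\dim(\fu_F\cap\fu_1)\le\dim\,(\fu_F+\ft)/\ft\le\rho(\ft)-b\le c-b .
\]
All these inequalities are thus equalities. The image of $V_w$ is Tate-linear, so its closure is weakly special by Theorem~\ref{thm linear L}. The fibres have dimension $c-b$, so $V'\to W_L$ is dominant, and hence so is $X\to W\times B$.

It follows that $\fu_F$ projects onto $\fg_x^1\subset\fu_2$. We also have $\fu_F\subset(\fu_F\cap\fu_1)\oplus\ft$, and $\ft$ projects isomorphically onto $\fg_x^1$. Therefore $\ft\subset\fu_F$. Since $\rho(\ft)=c$, the inequality \eqref{eq krull} gives
\begin{equation}\label{eq rank}
\dim\fu_X/\fu_F\ \ge\ \rho(\fu_F)\ \ge\ \rho(\ft)-(c-b)=b .
\end{equation}

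\smallskip\noindent\emph{Step 3: $\fu_{Y_i}\subset\fu_F$ for large $i$.}
By Lemma~\ref{lem lie}(a), we have $\fu_X=\fu_F\oplus\bar\fg^1$ for an ideal $\bar\fg$ of $\fg_X$. Let $\bar\sigma_i,\bar\sigma:\fg_x\to\bar\fg$ be the components of $\sigma_i,\sigma$. By Step 2, $\bar\sigma$ kills $\fg_x^1$, so it kills each noncompact simple ideal $\fa$ of $\fg_x$. Hence $\bar\sigma_i(\mu_\fa)\to0$. For $u\in\fa^1$ we have
\[
[\bar\sigma_i(\mu_\fa),\bar\sigma_i(u)]=\bar\sigma_i(u).
\]
An operator close to $0$ does not have the eigenvalue $1$. So $\bar\sigma_i(\fa^1)=0$ for large $i$, as claimed.

\smallskip\noindent\emph{Step 4: the $Y_i$ lie in fibres.}
Let $W_i$ be the smooth locus of the closure of the image of $Y_i$ in $W$, and let $Y_i^+$ be its preimage in $X$. These subvarieties again form a generic sequence. By Step 3 and Lemma~\ref{lem fibres}(a),(c), we have
\[
\fu_{Y_i^+}=\fu_{Y_i}+\fu_{Y_i^+/W_i}\subset\fu_F .
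\]
If $\dim W_i>0$ for infinitely many $i$, Lemma~\ref{lem limit} gives $\rho(\fu_F)\le b-1$, against \eqref{eq rank}. So almost all $y_i$ lie over $W(k)$. This completes the proof of part (a).

\smallskip\noindent\emph{Step 5: invariants.}
Suppose that $b>0$, so that $\bar\fg^1\ne0$ by \eqref{eq rank}. For large $i$, the variety $Y_i$ lies in a closed fibre. By Lemma~\ref{lem fibres}(b), $\fl_{Y_i}$ kills $\bar\fg^1\cong\fu_X/\fu_F$. A nonzero vector of $\bar\fg^1\subset\fu_1\oplus\fu_2$ has a nonzero component, which is a bilinear form on the \'etale Tate module of $A_{y_i}$ or of $A_x$ with finite Galois orbit. As the two varieties are isogenous, $x$ is not rigid.

So, if $x$ is rigid, then $b=0$, and $V$ is weakly special by Step 2.
\end{proof}

\subsection{Rigid points}

\begin{proposition}\label{prop rigid}
If the centre of $E=\End(A_x)\otimes\QQ$ is a product of totally real fields, then $x$ is rigid.
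\end{proposition}
\begin{proof}
Descend $A_x$ to a field finitely generated over $\mathbb F_p$. The identity component of its $\ell$-adic monodromy group is reductive with commutant $E\otimes\QQ_\ell$ \cite{zarhin}, and its derived group is the identity component of the geometric monodromy group \cite{deligne}. Its centre consists of symplectic similitudes in the centre of $E\otimes\QQ_\ell$, on which the Rosati involution is trivial. So the connected centre consists of scalars, and the geometric monodromy also has commutant $E\otimes\QQ_\ell$.

By Theorem~\ref{thm monodromy}, the commutant of $\fg_x$ in $\End(\VV)$ has dimension $\dim E$. It is therefore $E\otimes\Qp$, which has degree $0$. A bilinear form on $T$ with finite Galois orbit is an element of degree $1$ in $\End(\VV)$ that commutes with $\fg_x^{\ge0}$. It commutes with $\fg_x$ by Lemma~\ref{lem lie}(b), so it is zero.
\end{proof}

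Let $\Sh$ be the ordinary locus in the special fibre, over $k$, of a Shimura variety of Hodge type with hyperspecial level at $p$. It is smooth, and has a finite map to $\Aord$ for a suitable $g$. Say that $x\in\Sh(L)$ is \emph{rigid in $\Sh$} if $\fg_x^0$ kills no nonzero vector of $\fu_{\Sh}$. If $x$ has big monodromy in the sense of \cite{ls}, then $\fg_x=\fg_{\Sh}$ by Theorem~\ref{thm monodromy}. This algebra contains an element inducing its grading, so $x$ is rigid in $\Sh$.

\begin{corollary}\label{cor hodge}
Let $x$ be rigid in $\Sh$. Every irreducible component of the Zariski closure of a subset of its prime-to-$p$ Hecke orbit has weakly special image in $\Aord_L$.
\end{corollary}
\begin{proof}
In the proof of Theorem~\ref{thm apz}, we may take $f$ and $h$ to factor through $\Sh$, with the $y_i$ mapping to Hecke translates of $x$. Then $\bar\fg^1\subset f^*\fu_{\Sh}\oplus h^*\fu_{\Sh}$. Prime-to-$p$ Hecke correspondences are \'etale and preserve the $p$-divisible group, so on a cover of $Y_i$ the two summands are isomorphic. By Step 5, rigidity in $\Sh$ forces $b=0$.
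\end{proof}

\subsection{Atypical intersections}

\begin{theorem}\label{thm zp}
Let $V\subset\Aord_L$ be a closed subvariety whose $\ell$-adic monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Suppose that a family of atypical subvarieties of $V$, all of codimension $c$ in $V$, has Zariski dense union. Then $c=\dim V$, and $V$ is defined over $k$.
\end{theorem}
\begin{proof}
Special subvarieties are defined over $k$. So we may assume that $L=\overline{k(B)}$, where $X\to B$ is a fibration over $k$, with a map $f:X\to\Aord$, whose geometric generic fibre is open in $V$. The atypical subvarieties give a generic sequence $Y_i\subset X$ of codimension $c$. By (L4) and the definition of atypical subvarieties, $\dim\fu_{Y_i}+c<n$.

After passing to a subsequence, the $\fu_{Y_i}$ converge to a subspace $\ft$ with $\dim\ft+c<n$. By Lemma~\ref{lem limit} and Theorem~\ref{thm fibration}, a cover of $X$ has a fibration $X'\to W$ such that
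\[
\dim W\le c,\qquad\dim\fu_{X'/W}\le\dim\ft+c<n .
\]
By Theorem~\ref{thm monodromy}, $\fg_X=\mathfrak{sp}(\VV)$. The proper subspace $\fu_{X'/W}$ of $\fu$ is stable under $\fl_X$, so it is zero by Lemma~\ref{lem lie}(a). Thus $f$ is constant on the fibres of $X'\to W$, and
\[
\dim V\le\dim\overline{f(X)}\le\dim W\le c\le\dim V .
\]
Hence $c=\dim V$, and $V$ is the base change to $L$ of the $k$-variety $\overline{f(X)}$.
\end{proof}

Since only finitely many codimensions occur, Theorem B follows.

\end{document}
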